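\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vp}{\boldsymbol{\varphi}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bJ}{\mathbb{J}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
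\newcommand{\cM}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\intT}{\int_{\Td}}
\newcommand{\intQ}{\int_0^\tau\!\!\int_{\Td}}

\begin{document}

\title{Two phase flows of compressible viscous fluids\\ with general pressure or unbounded divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the sharp interface model of two compressible non--Newtonian fluids considered by Feireisl and Novotn\'y. If the divergence of the velocity is constrained and the bulk viscosity is positive, we construct dissipative varifold solutions for any surface tension, any $C^2$ pressure laws, unrelated dissipative potentials and every coercivity exponent $\alpha>\frac{2d}{d+2}$. We then remove the constraint on the divergence for fluids of power--law type, and identify the pressure and the viscous stress wherever the density is positive. For a single fluid this gives global weak solutions of the compressible power--law system in two and three dimensions, for $\alpha>\frac{3d+2}{d+2}$ and an explicit range of adiabatic exponents.
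\end{abstract}

\section{Introduction}

Two immiscible compressible fluids fill the flat torus $\Td$, $d=2,3$, of unit volume. Their state is given by the density $\vr$, the velocity $\vu$, and the characteristic function $\chi$ of the region occupied by the first fluid. In $Q=(0,T)\times\Td$ these satisfy
\begin{align}
\partial_t\chi+\vu\cdot\nabla\chi&=0,\label{i1}\\
\partial_t\vr+\Div(\vr\vu)&=0,\label{i2}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\chi,\vr)&=\Div\bS+\kappa H\mathbf n\,{\rm d}S_x|_{\Gamma(t)}.\label{i3}
\end{align}
Here $\Gamma(t)$ is the interface, $H\mathbf n$ is its mean curvature vector, and $\kappa\ge0$ is the surface tension. Each fluid has its own pressure $p_i$ and its own convex dissipative potential $F_i$, a function of the symmetric gradient $\bD\vu$:
\begin{equation}\label{i4}
p(\chi,\vr)=\chi p_1(\vr)+(1-\chi)p_2(\vr),\qquad \bS\in\partial F(\chi,\bD\vu),\quad F(\chi,\cdot)=\chi F_1+(1-\chi)F_2 .
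\end{equation}

\subsection{Varifold solutions}

Varifolds were introduced into this problem by Plotnikov \cite{Pl1,Pl2}, and the incompressible theory was developed by Abels \cite{Ab}. Feireisl and Novotn\'y \cite{FN} treated compressible fluids by means of a variational inequality. Following Feireisl, Liao and M\'alek \cite{FLM}, they assume that $F_i$ is infinite when $|\Div\vu|$ exceeds a given bound. They prove existence in two situations:
\begin{itemize}
\item $\kappa=0$, the pressures are increasing, $F_1$ and $F_2$ are comparable, and their coercivity exponent satisfies $\alpha\ge\frac{3d+2}{d+2}$;
\item $\kappa\geq0$, $\alpha>\frac{2d}{d+2}$, and the pressures are linear.
\end{itemize}

Without a bound on the divergence, even the case of one fluid is not well understood. Weak solutions are known for potentials of exponential growth (Mamontov \cite{Ma}), and dissipative solutions are constructed in \cite{AFN}; see also Basari\'c \cite{Ba} for linear pressure. For polynomial growth there are results for steady flows \cite{BS}, for Stokes type systems \cite{PS,BBS}, and in one dimension \cite{BBS,LYZ}. The existence of weak solutions to the evolutionary system in several dimensions is listed as open by Bresch, Lacave and Szlenk \cite{BLS}.

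\subsection{Results and methods}

Theorem \ref{T1} keeps the bound on the divergence. For fluids with positive bulk viscosity, it removes all the restrictions in the two items above, except for $\alpha>\frac{2d}{d+2}$. The proof does not use compactness of the density. Oscillations of the density can only be produced by oscillations of $\Div\vu$, which dissipate energy. On a short time interval of fixed length, this extra dissipation exceeds the error in the pressure. We then concatenate solutions, as is done for the Euler system in \cite{BFH}.

Theorem \ref{T2} removes the bound on the divergence. We compare the limit of the local energy balance with the local energy balance of the limit. This idea goes back to Zhikov and Pastukhova \cite{ZP}, and was used to propagate the pressure defect in Stokes and steady problems by Bresch and Burtea \cite{BB} and Burtea and Szlenk \cite{BS}. In the evolutionary problem the velocity may oscillate in time in the vacuum, which creates a defect in the energy flux. The main new step is to show that this defect does not act on the set $\{\vr>0\}$. We conclude with logarithmic cut--off functions in the spirit of Crippa and De Lellis \cite{CDL}. The same cut--offs, together with the one--sided Lipschitz estimate used by Caravenna and Crippa \cite{CC}, separate the mass from the interface. The pressure estimate uses the test function of Lions \cite{Li}.

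\section{Weak formulation}

Throughout the paper, the initial data satisfy
\begin{equation}\label{data}
\chi_0\in\{0,1\},\quad \kappa\chi_0\in BV(\Td),\quad 0<\underline\vr\le\vr_0\le\Ov\vr,\quad \vm_0\in L^2(\Td;\mathbb R^d).
\end{equation}
The equations \eqref{i1}, \eqref{i2} are understood in the sense of distributions, including the initial data, with \eqref{i1} written as $\partial_t\chi+\Div(\chi\vu)=\chi\Div\vu$. We abbreviate $L^a(0,T;X(\Td))$ to $L^aX$, write $a'$ for the conjugate exponent, and omit ${\rm d}x\,{\rm d}t$.

\subsection{Varifolds}

A varifold is an element $V$ of $L^\infty_{\rm weak*}(0,T;\cM^+(\Td\times S^{d-1}))$. Its mass at time $t$ is denoted by $|V_t|$, and its first variation is
\[
\langle\delta V_t;\vp\rangle=\int(\bI-z\otimes z):\nabla\vp\,{\rm d}V_t .
\]
It is \emph{compatible} with $\chi\in L^\infty_{\rm weak*}BV$ if, for a.a.\ $t$,
\begin{equation}\label{comp}
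\int\vp\cdot z\,{\rm d}V_t+\intT\vp\cdot{\rm d}\nabla\chi(t)=0\quad\mbox{for all }\vp\in C(\Td;\mathbb R^d).
\end{equation}
In that case $\|\nabla\chi(t)\|_{\cM}\le|V_t|$. If $\kappa=0$, all terms with $V$ or $\nabla\chi$ are absent.

\subsection{Dissipative varifold solutions}

Let $P_i(\vr)=\vr\int_1^\vr p_i(z)z^{-2}{\rm d}z$, $P(\chi,\cdot)=\chi P_1+(1-\chi)P_2$, and $\vm=\vr\vu$. Set
\begin{align*}
\cE(\tau)&=\intT\Big(\frac{|\vm|^2}{2\vr}+P(\chi,\vr)\Big)(\tau)+\kappa\|\nabla\chi(\tau)\|_{\cM},\\
\mathcal L_\tau(\vp)&=\Big[\intT\vm\cdot\vp\Big]_{t=0}^{t=\tau}-\intQ\big(\vm\cdot\partial_t\vp+\vm\otimes\vu:\nabla\vp+p(\chi,\vr)\Div\vp\big)+\kappa\int_0^\tau\langle\delta V;\vp\rangle ,
\end{align*}
and let $\cE_0$ be the energy of the data. The weak form of \eqref{i3} is $\mathcal L_\tau(\vp)+\intQ\bS:\bD\vp=0$. Combining it with the energy inequality and \eqref{i4} leads to the following notion from \cite{FN}.

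\begin{Definition}[{\bf dissipative varifold solution}]\label{D1}
We call $(\chi,\vr,\vu,V)$ a \emph{dissipative varifold solution} if the following holds.
\begin{itemize}
\item {\bf Regularity.} $\chi,\vr\in C([0,T];L^1)$, $\chi\in\{0,1\}$, $\vr$ and $1/\vr$ are bounded and positive, and $\vu\in L^\alpha W^{1,\alpha}$ for some $\alpha>1$. The momentum $\vm(t)$ is defined for every $t$, is bounded in $L^2$, has weakly bounded variation in time, and $\vm(0)=\vm_0$.
\item {\bf Transport.} The equations \eqref{i1}, \eqref{i2} hold, and so does \eqref{comp} if $\kappa>0$.
\item {\bf Momentum--energy balance.} For every $\tau\in[0,T]$ and every $\vp\in C^1(\Ov Q;\mathbb R^d)$ with $F_1(\bD\vp),F_2(\bD\vp)\in L^1(Q)$,
\begin{equation}\label{VI}
\cE(\tau)+\intQ F(\chi,\bD\vu)\le\cE_0+\mathcal L_\tau(\vp)+\intQ F(\chi,\bD\vp).
\end{equation}
\end{itemize}
The solution is \emph{energetic} if, for a.a.\ $\tau$, \eqref{VI} remains true with $\|\nabla\chi(\tau)\|_{\cM}$ replaced by $|V_\tau|$.
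\end{Definition}

\begin{Remark}
We depart from the text of \cite{FN} in three places. The varifold term has the sign for which the energy balance holds. The constraint \eqref{H3} below is two--sided, which is how it is used there. Finally, we do not ask $\vm$ to be continuous in time, since continuity at $t=0$ would force $|\Div(\vm_0/\vr_0)|\le\Ov d$. The energetic property is not required in \cite{FN}. It corresponds to the energy inequality used by Fischer and Hensel \cite{FH}.
\end{Remark}

\section{Hypotheses and main results}

The potentials $F_i:\mathbb R^{d\times d}_{\rm sym}\to[0,\infty]$ are always convex and lower semicontinuous, with $F_i(0)=0$. We start with the hypotheses of \cite{FN}:
\begin{gather}
0\in{\rm int}({\rm Dom}\,F_1\cap{\rm Dom}\,F_2),\label{H1}\\
F_i(\bD)\ge c\big|\bD-\tfrac1d(\tr\bD)\bI\big|^\alpha-C\quad\mbox{for some }\alpha>\tfrac{2d}{d+2},\label{H2}\\
F_i(\bD)=\infty\quad\mbox{if }|\tr\bD|>\Ov d .\label{H3}
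\end{gather}
We say that the \emph{bulk viscosity is positive} if
\begin{equation}\label{H4}
\bD\mapsto F_i(\bD)-\lambda|\tr\bD|^2\quad\mbox{is convex for some }\lambda>0,\quad i=1,2.
\end{equation}

\begin{Theorem}[{\bf Bounded divergence}]\label{T1}
Assume \eqref{data} and \eqref{H1}--\eqref{H3}.
\begin{itemize}
\item[(a)] If \eqref{H4} holds, then for any $\kappa\ge0$ and any $p_1,p_2\in C^2(0,\infty)$, monotone or not, there is an energetic dissipative varifold solution in $Q$.
\item[(b)] Without \eqref{H4}, for any $\kappa>0$ and any non--decreasing $p_1,p_2\in C^1(0,\infty)$ there is a dissipative varifold solution in $Q$.
\end{itemize}
\end{Theorem}

Part (b) extends the result of \cite{FN} with surface tension from linear to all monotone pressures. Its proof hides the pressure defect in $V$, which is possible because \eqref{VI} does not control $|V|$. This is why we insist on energetic solutions in (a).

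Next we replace \eqref{H1}--\eqref{H4} by
\begin{gather}
c|\bD|^\alpha-C\le F_i(\bD)\le C(1+|\bD|^\alpha),\qquad\alpha>2,\label{G1}\\
\begin{gathered}p_i\in C^1[0,\infty)\cap C^2(0,\infty),\quad p_i(0)=0,\quad p_i'>0\mbox{ in }(0,\infty),\\ c\vr^{\gamma_i-1}\le p_i'(\vr)\le C\vr^{\gamma_i-1}\ \mbox{ for }\vr\ge1,\end{gathered}\label{G2}\\
\frac1\gamma+2\Big(\frac1\alpha-\frac1d\Big)_++\frac1\alpha\max\Big\{1,\frac2{\alpha-1}\Big\}<1,\qquad\gamma=\min\{\gamma_1,\gamma_2\}>1.\label{G3}
\end{gather}
For $\alpha\ge3$, condition \eqref{G3} says $\gamma>\frac{\alpha}{\alpha-1}$. For $\alpha<3$ it says
\[
\gamma>\frac{\alpha(\alpha-1)}{(\alpha+1)(\alpha-2)}\quad\mbox{if }d=2,\qquad\qquad \alpha>\frac{11}5,\ \ \gamma>\frac{3(\alpha-1)}{5\alpha-11}\quad\mbox{if }d=3 .
\]
Let $W_i(\bD,\bS)=F_i(\bD)+F_i^*(\bS)$, where $F_i^*$ is the convex conjugate, and let $W_0$ be the convex envelope of $\min\{W_1,W_2\}$. The dissipation rate is
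\[
W=\chi W_1(\bD\vu,\bS)+(1-\chi)W_2(\bD\vu,\bS),
\]
except that for $\kappa=0$ we put $W=W_0(\bD\vu,\bS)$ on $\{\vr=0\}$. Wherever the first formula applies, $\bS\in\partial F(\chi,\bD\vu)$ is equivalent to $W\leq\bS:\bD\vu$, and then equality holds.

\begin{Theorem}[{\bf Unbounded divergence}]\label{T2}
Assume \eqref{data} and \eqref{G1}--\eqref{G3}. If $\kappa>0$, assume also that $\alpha>d$ and that $\chi_0=1_{\Omega_0}$ for a Lipschitz domain $\Omega_0$ with non--empty boundary. Then there exist
\begin{gather*}
\chi,\vr\in C([0,T];L^1),\quad\chi\in\{0,1\},\quad0\le\vr\in L^\infty L^\gamma,\quad\vu\in L^\alpha W^{1,\alpha},\\
\vm=\vr\vu\in C_{\rm weak}([0,T];L^{\frac{2\gamma}{\gamma+1}}),\quad \bS\in L^{\alpha'}(Q),\quad\pi\in L^\infty_{\rm weak*}(0,T;\cM^+(\Td)),
\end{gather*}
and a varifold $V$, which attain the data, satisfy \eqref{i1}, \eqref{i2}, and have the following properties.
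\begin{itemize}
\item[(i)] $\mathcal L_\tau(\vp)+\intQ\bS:\bD\vp=\intQ\Div\vp\,{\rm d}\pi_t$ for all $\tau$ and all $\vp\in C^1(\Ov Q;\mathbb R^d)$.
\item[(ii)] $\bS\in\partial F(\chi,\bD\vu)$ a.e.\ in $\{\vr>0\}$.
\item[(iii)] For a.a.\ $\tau$, and a constant $c_0>0$ depending only on $p_1,p_2$,
\[
\intT\Big(\frac12\vr|\vu|^2+P(\chi,\vr)\Big)(\tau)+\kappa|V_\tau|+c_0\pi_\tau(\Td)+\intQ W\le\cE_0 .
\]
\item[(iv)] If $\kappa=0$, then $\pi=0$. If moreover $F_1=F_2$, then (ii) holds a.e.\ in $Q$.
\item[(v)] If $\kappa>0$, then \eqref{comp} holds, and $V$ and $\pi$ are carried by a closed set $\Sigma\subset\Ov Q$ such that $\vr=0$ a.e.\ in $\Sigma$.
\end{itemize}
\end{Theorem}

Taking $\chi_0\equiv1$, $\kappa=0$ and $F_1=F_2$ we obtain the following.

\begin{Corollary}[{\bf One fluid}]
Let $a>0$, let $\alpha>2$ and $\gamma>1$ satisfy \eqref{G3}, and let $\vr_0,\vm_0$ be as in \eqref{data}. Then the system
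\[
\partial_t\vr+\Div(\vr\vu)=0,\qquad\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+a\nabla\vr^\gamma=\Div\big(|\bD\vu|^{\alpha-2}\bD\vu\big)
\]
has a renormalized weak solution in $Q$ satisfying the energy inequality.
\end{Corollary}

\begin{Remark}
These results fall short of a complete theory in the following respects. Theorem \ref{T1}(a) needs \eqref{H4}, which is not assumed in \cite{FN}, and it does not assert \eqref{i4} pointwise. Theorem \ref{T2} does not reach the Newtonian exponent $\alpha=2$, and it identifies $\bS$ in the vacuum only as stated in (iv). For $\kappa>0$ we cannot exclude the measure $\pi$, which may be thought of as the Laplace pressure of bubbles hidden in the interface.
\end{Remark}

\section{Basic approximation scheme}

Let $\eta$ be a radial mollifier that is positive exactly in the open unit ball, and let $[f]_r=\eta_r*f$ be the convolution in $x$. For $\ell\ge0$ and $N\in\mathbb N$ put
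\[
\cA f=[f]_\ell\quad(\cA f=f\mbox{ if }\ell=0),\qquad\cH f=f-\cA f,\qquad\cH_Nf=[\cH f]_{1/N}.
\]
These operators are symmetric. The operator $\Delta^{-1}$ acts on the mean--free part of its argument. Let $X_N$ be the space of vector trigonometric polynomials of degree at most $N$.

We fix locally Lipschitz maps $\bS_i$ with $\bS_i(\bD):\bD\ge c|\bD|-C$, and a smooth, odd, increasing function $G$ with $|G(z)|\le|z|$. The pressures will always be $C^1$ and satisfy $p_i(0)=P_i(0)=0$, $P_i\ge-C(1+\vr)$, $|p_i|\le C(1+|P_i|)$. The unknowns are $\vu\in C^1([0,T];X_N)$, $\chi$, and two partial densities $\vr^1,\vr^2$. We write
\begin{gather}
\vr=\vr^1+\vr^2,\qquad p=p_1(\vr^1)+p_2(\vr^2),\qquad P=P_1(\vr^1)+P_2(\vr^2),\notag\\
\bS=\chi\bS_1(\bD\vu)+(1-\chi)\bS_2(\bD\vu),\notag\\
\omega=G(\cH_Np),\qquad\vv=\cA\vu+\nabla\Delta^{-1}\cH_N\omega,\qquad\vw=\begin{cases}\vv&\mbox{if }\kappa=0,\\ \cA\vu&\mbox{if }\kappa>0.\end{cases}\label{b1}
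\end{gather}
The approximate problem reads
\begin{gather}
\partial_t\vr^i+\Div(\vr^i\vv)=0,\qquad\partial_t\chi+\vw\cdot\nabla\chi=0,\label{b2}\\
\frac{{\rm d}}{{\rm d}t}\intT\vr\vu\cdot\vp=\intT\big(\vr\vu\cdot(\vv\cdot\nabla)\vp+\cA p\,\Div\vp-\bS:\bD\vp\big)-\kappa\langle\delta V;\cA\vp\rangle,\quad\vp\in X_N.\label{b3}
\end{gather}
Here $V$ is the varifold of the reduced boundary of $\{\chi=1\}$ with its outer normal. The initial values are $\chi_0$, $\vr^1_0=\chi_0\vr_0$, $\vr_0^2=(1-\chi_0)\vr_0$, and the projection of $\vm_0/\vr_0$ onto $X_N$ in $L^2(\vr_0{\rm d}x)$. For $\ell=0$ we simply have $\vv=\vw=\vu$. For $\ell>0$, the second term in $\vv$ prevents the pressure from concentrating at scales below $\ell$.

\subsection{Energy estimates}

Take as unknowns the flows of $\vv$ and $\vw$, as $C^1$ maps, and the vector $\vu\in X_N$. In Lagrangian coordinates, all the integrals above are taken with respect to the fixed measures ${\rm d}x$ and $|\nabla\chi_0|$, and they depend on these unknowns in a locally Lipschitz way. Hence the Picard--Lindel\"of theorem gives a local solution.

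The derivative of the perimeter along the flow of $\vw$ is $\langle\delta V;\vw\rangle$, see \cite[Theorem 17.5]{Mag}. Moreover,
\begin{equation}\label{b4}
-\frac{{\rm d}}{{\rm d}t}\intT P=\intT p\Div\vv=\intT(\cA p\,\Div\vu+\omega\,\cH_Np).
\end{equation}
Testing \eqref{b3} with $\vu$, we therefore get
\begin{equation}\label{b5}
\intT\Big(\frac12\vr|\vu|^2+P\Big)(\tau)+\kappa|V_\tau|+\intQ(\bS:\bD\vu+\omega\,\cH_Np)\le\cE_0 .
\end{equation}
For fixed $N$, this bounds $\nabla\vv$ and $\nabla\vw$ in $L^1C^1$. Consequently $\vr$, $1/\vr$ and $\vu$ stay bounded, and the solution is global.

\subsection{Renormalization}\label{DL}

We use the following results of DiPerna and Lions \cite{DL}. If $\vu\in L^\alpha W^{1,\alpha}$ and $f\in L^{\alpha'}$, then
\begin{equation}\label{b6}
\Div([f]_r\vu)-[\Div(f\vu)]_r\to0\quad\mbox{in }L^1\mbox{ as }r\to0,
\end{equation}
and the same holds locally. Consequently, solutions of \eqref{i2} in $L^\infty L^{\alpha'}$ and bounded solutions of \eqref{i1} belong to $C([0,T];L^1)$ and obey the chain rule, also for functions of several solutions.

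In particular, if $\vr^1,\vr^2\ge0$ solve \eqref{i2}, then so does $\min\{\vr^1,\vr^2\}$. Thus \emph{the relation $\vr^1\vr^2=0$ persists in time}. Also, $1_{\{\vr^1>0\}}$ solves \eqref{i1}, and the product of a solution of \eqref{i1} with a solution of \eqref{i2} solves \eqref{i2}.

\section{Fluids with bounded divergence}\label{S5}

We prove Theorem \ref{T1}. We may assume $\alpha\le2$. By \eqref{H2} and \eqref{H3}, $F_i\ge c|\bD|^\alpha-C$. In order to restart the construction later, we allow any data with $\underline\vr\exp(-\Ov dT)\le\vr_0\le\Ov\vr\exp(\Ov dT)$. Put
\[
I=\big[\underline\vr\exp(-3\Ov dT-1),\ \Ov\vr\exp(3\Ov dT+1)\big],
\]
and modify $p_i$ outside $I$ so that it has compact support in $(0,\infty)$. On $I$ this changes $P_i$ at most by a linear function, which is immaterial because the mass of each phase is conserved.

\subsection{Limit $N\to\infty$}

Take $\ell=0$, and let $\bS_i$ be the Yosida approximation of $\partial F_i$ with parameter $\ep_N=N^{-d-1}$. Then
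\[
\bD\vu_N=\bJ_N+\ep_N\bS_N,\qquad\bS_N\in\partial F(\chi_N,\bJ_N),\qquad|\tr\bJ_N|\le\Ov d,
\]
and for every matrix $\mathbb B$,
\begin{equation}\label{c1}
\bS_N:(\bD\vu_N-\mathbb B)\ge F(\chi_N,\bJ_N)-F(\chi_N,\mathbb B)+\ep_N|\bS_N|^2 .
\end{equation}
Choose for $\mathbb B$ a small fixed multiple of $\bS_N/|\bS_N|$. By \eqref{H1} and \eqref{b5}, $\bJ_N$ is bounded in $L^\alpha(Q)$, $\bS_N$ is bounded in $L^1(Q)$, and $\|\bD\vu_N-\bJ_N\|_{L^2(Q)}\le C\sqrt{\ep_N}$.

A trigonometric polynomial $f$ of degree $N$ satisfies $|f|\ge\frac34\|f\|_\infty$ on some ball of radius $c/N$. Hence $\|f\|_\infty\le2\Ov d+CN^{d/2}\|(|f|-\Ov d)_+\|_2$. Applying this to $\Div\vu_N$, we get $\|\Div\vu_N\|_{L^1L^\infty}\le2\Ov dT+1$ for large $N$, so $\vr_N$ takes values in $I$. By \eqref{b5} and Korn's inequality, $\vu_N$ is bounded in $L^\infty L^2\cap L^\alpha W^{1,\alpha}$.

Along a subsequence, $\vu_N\rightharpoonup\vu$ with $|\Div\vu|\le\Ov d$, $V_N\rightharpoonup V$, and $\vr^i_N\to\vr^i$ in $C_{\rm weak}([0,T];L^2)$. By \eqref{b3}, the variation of $t\mapsto\int\vm_N\cdot\vp$ is at most $C\|\vp\|_{C^1}$ for $\vp\in X_N$. Helly's theorem gives $\vm_N(t)\rightharpoonup\vm(t)$ in $L^2$ for every $t$.

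The embedding $L^2\subset W^{-1,\alpha'}$ is compact, so $\vr_N^i$ and $\vm_N$ converge strongly in $L^{\alpha'}W^{-1,\alpha'}$. It follows that $\vr^i$ solve \eqref{i2}, that $\vm=\vr\vu$, and that $\int_Q\vr_N|\vu_N-\vu|^2\to0$. Thus $\vu_N\to\vu$ in $L^2(Q)$.

By Section \ref{DL}, $\vr^1\vr^2=0$, and $\chi=1_{\{\vr^1>0\}}$ solves \eqref{i1}. Since $\chi_N\le C\vr_N^1$ and $1-\chi_N\le C\vr_N^2$, we have $\chi_N(t)\to\chi(t)$ in $L^1$ for every $t$. The relation \eqref{comp} passes to the limit.

\subsection{The defects}

Passing to a further subsequence, the bounded functions $p(\chi_N,\vr_N)$, $|\vr_N-\vr|^2$ and $|\tr\bJ_N-\Div\vu|^2$ converge weakly-$*$ to some $\Ov p$, $y$ and $z$. Let
\[
Y(\tau)=\intQ y,\qquad Z(\tau)=\intQ z .
\]
Assume the hypotheses of (a). The function $\widetilde F_i=F_i-\lambda|\tr(\cdot)|^2$ is convex and lower semicontinuous. Moreover $\chi_N\widetilde F_1(\bJ_N)=\widetilde F_1(\chi_N\bJ_N)$ and $\chi_N\bJ_N\rightharpoonup\chi\bD\vu$, and similarly for the second phase. Therefore
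\begin{equation}\label{c2}
\liminf_{N\to\infty}\intQ F(\chi_N,\bJ_N)\ge\intQ F(\chi,\bD\vu)+\lambda Z(\tau).
\end{equation}

Renormalization gives
\[
\intT(\vr_N\log\vr_N-\vr\log\vr)(\tau)=-\intQ(\vr_N-\vr)(\tr\bJ_N-\Div\vu)+o(1).
\]
As $\vr\log\vr$ is uniformly convex on $I$, we deduce
\[
\limsup_{N\to\infty}\|(\vr_N-\vr)(\tau)\|_2^2\le C\sqrt{Y(\tau)Z(\tau)} .
\]
Integration in time yields $Y(\tau)\le C\tau\sqrt{Y(\tau)Z(\tau)}$. Hence
\[
Y(\tau)\le C\tau^2Z(\tau),\qquad\limsup_{N\to\infty}\|(\vr_N-\vr)(\tau)\|_2^2\le C\tau Z(\tau).
\]
We expand $p_i$ and $P_i$ to second order around $\vr$. The linear terms vanish in the limit, so
\begin{equation}\label{c3}
\begin{gathered}
\intQ|\Ov p-p(\chi,\vr)|\le C\tau^2Z(\tau),\\
\liminf_{N\to\infty}\intT P(\chi_N,\vr_N)(\tau)\ge\intT P(\chi,\vr)(\tau)-C\tau Z(\tau).
\end{gathered}
\end{equation}
The constant $C$ depends only on $I$, $p_1$ and $p_2$.

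\subsection{Conclusion}

Let $\vp$ be admissible in \eqref{VI}. Then $|\Div\vp|\le\Ov d$. Let $\vp_N\in C^1([0,T];X_N)$ be its Fej\'er means in $x$. They converge to $\vp$ in $C^1(\Ov Q)$. By Jensen's inequality, $F_i(\bD\vp_N)$ is at most the Fej\'er mean of $F_i(\bD\vp)$, so
\[
\limsup_{N\to\infty}\intQ F(\chi_N,\bD\vp_N)\le\intQ F(\chi,\bD\vp).
\]
Test \eqref{b3} with $\vp_N$, subtract the result from \eqref{b5}, and use \eqref{c1} with $\mathbb B=\bD\vp_N$. By \eqref{c2} and \eqref{c3}, for every $\tau$,
\begin{multline*}
\intT\Big(\frac{|\vm|^2}{2\vr}+P(\chi,\vr)\Big)(\tau)+\kappa\limsup_{N\to\infty}|V_{N,\tau}|+\intQ F(\chi,\bD\vu)+\big(\lambda-C\tau-C\Ov d\tau^2\big)Z(\tau)\\
\le\cE_0+\mathcal L_\tau(\vp)+\intQ F(\chi,\bD\vp).
\end{multline*}
The upper limit is at least $\|\nabla\chi(\tau)\|_{\cM}$ for every $\tau$. By Fatou's lemma, it is at least $|V_\tau|$ for a.a.\ $\tau$.

We have thus found an energetic solution on $[0,T_0]$, where $T_0>0$ depends only on $\lambda,\Ov d,I,p_1,p_2$. Since $|\Div\vu|\le\Ov d$, the bounds on its density deteriorate at most by the factors $\exp(\pm\Ov dt)$. We may therefore restart from $(\chi,\vr,\vm)(T_0)$, and we reach the time $T$ in finitely many steps. The inequalities on consecutive intervals add up. This proves (a).

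In case (b), the inequality \eqref{c2} holds with $\lambda=0$, and $P_i$ is convex on $I$. The same limit gives \eqref{VI} on the whole of $[0,T]$, but with $\Ov p$ in place of $p(\chi,\vr)$ in $\mathcal L_\tau$. Let $\varsigma$ be the uniform probability measure on $S^{d-1}$ and set
\[
V'=\frac d{\kappa(d-1)}\Big(\|\Ov p-p(\chi,\vr)\|_\infty-\Ov p+p(\chi,\vr)\Big)\,{\rm d}x\otimes\varsigma\ \ge0 .
\]
Then $\kappa\langle\delta V';\vp\rangle=-\intT(\Ov p-p(\chi,\vr))\Div\vp$, and $V'$ does not contribute to \eqref{comp}. Hence $(\chi,\vr,\vu,V+V')$ is the desired solution. Theorem \ref{T1} is proved.

\section{Fluids with unbounded divergence}

We prove Theorem \ref{T2}. By \eqref{G3}, we have $\gamma>\alpha'$, and we can fix $s\in(\alpha,\infty)$ and $0<\vartheta<\min\{1,\alpha-2\}$ such that
\[
W^{1,\alpha}\subset L^s,\qquad\frac1\gamma+\frac2s+\frac2{\alpha(1+\vartheta)}<1 .
\]
Put $\frac1q=1-\frac1\alpha-\frac1s$. Writing $\vr|\vu|=(\vr|\vu|^2)^{\frac{1-\vartheta}2}\vr^{\frac{1+\vartheta}2}|\vu|^\vartheta$, we obtain from H\"older's inequality
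\begin{equation}\label{d1}
\|\vr\vu\|_q\le C\|\vu\|_{W^{1,\alpha}}^\vartheta\quad\mbox{whenever }\intT(\vr|\vu|^2+\vr^\gamma)\le C .
\end{equation}

The next lemma is proved by time differences; compare Frehse and R\r u\v zi\v cka \cite{FR}. Our convention is $(\vu\otimes\vv):\nabla\vp=\vu\cdot(\vv\cdot\nabla)\vp$.

\begin{Lemma}\label{LK}
Let $\vu,\vv\in L^\alpha W^{1,\alpha}$, $0\le\vr\in L^\infty L^\gamma$, and $\vr\vu,\vr\vv\in L^{\frac\alpha{\alpha-2}}L^q$. Suppose that in an open subset of $Q$,
\[
\partial_t\vr+\Div(\vr\vv)=0,\qquad\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vv)=\Div\bT,
\]
with $\bT\in L^{\alpha'}_{\rm loc}$ symmetric. Then, in that set, $K=\frac12\vr|\vu|^2$ satisfies
\[
\partial_tK+\Div(K\vv-\bT\vu)+\bT:\bD\vu=0.
\]
\end{Lemma}

\begin{proof}
Let $f^h=f(\cdot+h)$ and $\{f\}_h=\frac1h\int_t^{t+h}f$. We have the algebraic identity
\[
K^h-K=\tfrac12(\vm^h-\vm)\cdot(\vu^h+\vu)-\tfrac12(\vr^h-\vr)\,\vu^h\cdot\vu .
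\]
Multiply it by $\psi/h$, where $\psi$ is a test function, and use the two equations:
\[
\int_Q\psi\frac{K^h-K}h=\frac12\int_Q\{\vr\vu\otimes\vv-\bT\}_h:\nabla\big(\psi(\vu^h+\vu)\big)-\frac12\int_Q\{\vr\vv\}_h\cdot\nabla(\psi\,\vu^h\cdot\vu).
\]
Here $\vr\vu\otimes\vv\in L^{\alpha'}(Q)$, and $\nabla(\psi\,\vu^h\cdot\vu)\to\nabla(\psi|\vu|^2)$ in $L^{\alpha/2}L^{q'}$. Letting $h\to0$ gives the claim.
\end{proof}

\subsection{Limit $N\to\infty$}

Fix $\ell>0$. Take
\[
\theta=\frac1{\alpha-1},\qquad G(z)=z(1+z^2)^{\frac{\theta-1}2},\qquad\bS_i=\nabla F_i^N,
\]
where $F_i^N$ is the mollification of $F_i$ at scale $1/N$. Then
\[
F_i\le F_i^N\le F_i+\tfrac CN(1+|\bD|^{\alpha-1}),\qquad|G(z)|^\alpha+|z|^{\alpha'}\le C(1+zG(z)).
\]
We combine \eqref{b5} with the inequalities of Korn and Poincar\'e; the mean of $\vu$ is controlled because the mass is conserved and $\vr\in L^\infty L^{\alpha'}$. This yields, uniformly in $N$ and $\ell$,
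\begin{equation}\label{d2}
\begin{gathered}
\sup_t\Big(\intT(\vr|\vu|^2+\vr^\gamma+p)+\kappa|V_t|\Big)\le C,\qquad \|\vv-\cA\vu\|_{L^\alpha(Q)}\le C\ell,\\
\|(\vu,\vv)\|_{L^\alpha W^{1,\alpha}}+\|\omega\|_{L^\alpha(Q)}+\|(\bS,\cH_Np)\|_{L^{\alpha'}(Q)}\le C .
\end{gathered}
\end{equation}

The next bounds depend on $\ell$. As $p\ge0$ is bounded in $L^\infty L^1$, we have $\cH_Np\ge-C_\ell$. Hence $\omega\ge-C_\ell$ and $\|\omega\|_{L^\infty L^1}\le C$, and so $\cH_N\omega\ge-C_\ell$. Since $\Div\vv=\cA\Div\vu+\cH_N\omega$, it follows that $\vr\le C_\ell$. Then $p$ and $\omega$ are bounded, so $\vr\ge1/C_\ell$ and $\vu$ is bounded in $L^\infty L^2$. Thus $|\vv|+|\Div\vv|\le C_\ell$.

We now argue as in Section \ref{S5}. Along a subsequence, $\vr_N^i$ and $\vm_N$ converge in $C_{\rm weak}([0,T];L^2)$, $\vu_N\to\vu$ in $L^2(Q)$, and $\vv_N\rightharpoonup\vv$. The limit densities solve \eqref{b2}, and $1_{\{\vr_N^1>0\}}$ converges strongly at each time.

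Let $\Ov p$, $\omega$ and $y$ be the weak limits of $p_N$, $\omega_N$ and $|\vr_N-\vr|^2$. By \eqref{b4} and the monotonicity of $G$,
\[
\liminf_{N\to\infty}\intQ p_N\Div\vv_N\ge\intQ(\cA\Ov p\,\Div\vu+\omega\,\cH\Ov p)=\intQ\Ov p\Div\vv .
\]
Subtract the balance of $P$ from that of $P_N$. Since $P_i''>0$, Taylor's formula gives
\[
\limsup_{N\to\infty}\|(\vr_N-\vr)(\tau)\|_2^2\le C_\ell\intQ|\Ov p-p|\le C_\ell\intQ y .
\]
By Gronwall's lemma, $y=0$. Thus $\vr_N^i$, $\omega_N$ and $\vv_N$ converge strongly, and \eqref{b1} holds in the limit with $\cH$ in place of $\cH_N$.

If $\kappa=0$, then $\chi_N=1_{\{\vr_N^1>0\}}$. If $\kappa>0$, the flows of $\cA\vu_N$ converge in $C([0,T];C^1)$. In both cases $\chi_N\to\chi$ in $L^1(Q)$. With $\bS$ the weak limit of $\bS_N$, we obtain
\begin{equation}\label{d3}
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vv)=\Div(\bS-\cA p\,\bI+\mathbb K).
\end{equation}
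Here $\mathbb K$ is defined by $\intT\mathbb K:\nabla\vp=\kappa\langle\delta V;\cA\vp\rangle$. It is bounded and vanishes outside the $\ell$--neighbourhood of the interface.

Apply Lemma \ref{LK} to \eqref{d3} with test functions that depend only on time. The kinetic energy is lower semicontinuous at $t=0$, so for a.a.\ $\tau$,
\[
\intT K(\tau)+\intQ(\bS-\cA p\,\bI+\mathbb K):\bD\vu\ge\intT\frac{|\vm_0|^2}{2\vr_0}.
\]
The Galerkin solutions satisfy the opposite inequality. Hence $\limsup\intQ\bS_N:\bD\vu_N\le\intQ\bS:\bD\vu$. For $\mathbb B\in L^\alpha(Q)$ we can therefore pass to the limit in
\[
\intQ\big(F^N(\chi_N,\mathbb B)-F^N(\chi_N,\bD\vu_N)\big)\ge\intQ\bS_N:(\mathbb B-\bD\vu_N).
\]
This shows that $\bS\in\partial F(\chi,\bD\vu)$ a.e. The choice $\mathbb B=\bD\vu$ also gives the reverse bound for the lower limit of $\intQ\bS_N:\bD\vu_N$. Thus \eqref{b5} and \eqref{d2} hold in the limit, with $\cH$ in place of $\cH_N$.

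\subsection{Limit $\ell\to0$}

Let $\ell_n\to0$, and index the solutions just obtained by $n$. We pass to subsequences without further mention. By \eqref{d2}, $\vu_n$ and $\vv_n$ converge weakly in $L^\alpha W^{1,\alpha}$ to the same limit $\vu$. Also $\bS_n\rightharpoonup\bS$ in $L^{\alpha'}(Q)$ and $V_n\rightharpoonup V$, while $p_n\rightharpoonup\Ov p$ and $P_n\rightharpoonup\Ov P$ in $L^\infty_{\rm weak*}\cM$.

The equations, \eqref{d1} and the Aubin--Lions--Simon lemma \cite[Corollary 4]{Si} give
\[
\vr_n^i\to\vr^i\ \mbox{ in }C([0,T];W^{-1,\alpha'}),\qquad\vm_n\to\vm\ \mbox{ in }L^{\alpha'}W^{-1,\alpha'}\mbox{ and in }C_{\rm weak}([0,T];L^{\frac{2\gamma}{\gamma+1}}).
\]
Hence $\vr^i$ solve \eqref{i2}, $\vr^1\vr^2=0$, and $\vm=\vr\vu$. Both $\vm_n\otimes\vu_n$ and $\vm_n\otimes\vv_n$ converge weakly to $\vr\vu\otimes\vu$. In particular, $\widetilde\vu_n=\vu_n-\vu$ satisfies $\int_Q\vr_n|\widetilde\vu_n|^2\to0$. The momentum equation holds in the limit with the pressure $\Ov p$.

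If $\kappa=0$, we define $\chi=1_{\{\vr^1>0\}}$. If $\kappa>0$, the $BV$ bound gives $\chi_n\to\chi$ in $C([0,T];L^1)$, and \eqref{comp} follows. In both cases $\chi$ solves \eqref{i1}, and $\vr^1=\chi\vr$ by Section \ref{DL}. From now on, $p=p(\chi,\vr)$, $P=P(\chi,\vr)$, $K=\frac12\vr|\vu|^2$, and $D_t=\partial_t+\vu\cdot\nabla$.

We need two more convergences:
\begin{equation}\label{d4}
K_n\vv_n\rightharpoonup K\vu\ \mbox{ in }L^1(Q),\qquad1_{\{\vr\ge\sigma\}}\widetilde\vu_n\to0\ \mbox{ in }L^\alpha(Q)\mbox{ for every }\sigma>0 .
\end{equation}
By \eqref{d1}, $K_n\vv_n$ is bounded in $L^a(Q)$ for some $a>1$, because $2+\vartheta<\alpha$ and $\frac1q+\frac2s<1$. The difference $K_n\vv_n-\frac12|\vu|^2\vr_n\vv_n$ tends to zero in measure, and $\vr_n\vv_n\rightharpoonup\vr\vu$ in $L^1(Q)$. This identifies the weak limit on each set $\{|\vu|\le M\}$, and proves the first claim.

For the second claim, write
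\[
\intT\vr|\widetilde\vu_n|\le\intT\vr_n|\widetilde\vu_n|+\|\vr_n-\vr\|_{W^{-1,\alpha'}}\|\widetilde\vu_n\|_{W^{1,\alpha}} .
\]
The first term on the right tends to zero in $L^2(0,T)$ and is dominated by $C(1+\|\vu(t)\|_{W^{1,\alpha}})$. So both terms tend to zero in $L^\alpha(0,T)$. Interpolation with the bound in $L^\alpha L^s$ finishes the proof of \eqref{d4}.

\subsection{The interface}

Fix smooth non--decreasing functions $\beta_k:[0,\infty)\to[0,1]$ such that
\[
\beta_k(z)=0\ \mbox{ for }z\le\exp(-2k),\qquad\beta_k(z)=1\ \mbox{ for }z\ge\exp(-k),\qquad z\beta_k'(z)\le C/k .
\]
If $\kappa=0$, we set $\Sigma=\emptyset$, $U=\Ov Q$ and $\psi_k\equiv1$.

Let $\kappa>0$, so that $\alpha>d$. Let $\Theta_n(t,x)$ be the distance from $x$ to the image of $\partial\Omega_0$ under the flow of $\vw_n$. Fix $a\in(d,\alpha)$. By Morrey's inequality,
\[
|\vw_n(t,x)-\vw_n(t,y)|\le g_n(t,x)|x-y|\quad\mbox{for all }y,\qquad g_n=C\big(M|\nabla\vw_n|^a\big)^{1/a},
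\]
where $M$ is the maximal operator. The functions $g_n$ are bounded in $L^\alpha(Q)$; let $g$ be their weak limit. Following the trajectories of $x$ and of a nearest point of the interface, we find
\[
|\partial_t\Theta_n+\vw_n\cdot\nabla\Theta_n|\le g_n\Theta_n\quad\mbox{a.e.}
\]
Moreover, $|\nabla\Theta_n|\le1$ and $|\partial_t\Theta_n|\le\|\vw_n(t)\|_\infty$, which is bounded in $L^\alpha(0,T)$. So $\Theta_n\to\Theta$ uniformly. Writing $\vw_n\cdot\nabla\Theta_n=\Div(\Theta_n\vw_n)-\Theta_n\Div\vw_n$, we get $|D_t\Theta|\le g\Theta$ in the limit.

Set $\Sigma=\{\Theta=0\}$, $U=\Ov Q\setminus\Sigma$ and $\psi_k=\beta_k(\Theta)$. Then $\psi_k$ has compact support in $U$, $\psi_k\to1$ in $U$, and
\begin{equation}\label{d5}
\int_Q\vr\,|D_t\psi_k|\le\frac Ck\int_Q\vr g\le\frac Ck .
\end{equation}
Test \eqref{i2} with $\psi_k$ and let $k\to\infty$. Since $|\partial\Omega_0|=0$, the whole mass lies in $U$ at each time. Thus $\vr=0$ a.e.\ in $\Sigma$. Finally, $V$ is carried by $\Sigma$, and $\mathbb K_n=0$ on any compact subset of $U$ for large $n$.

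\subsection{Pressure estimates}

\begin{Lemma}\label{LP}
The sequences $p_n$ and $P_n$ are bounded in $L^{\alpha'}$ on compact subsets of $U$.
\end{Lemma}

\begin{proof}
We drop the index $n$. Let $0\le\psi\le1$ be smooth with compact support in $U$, and take $\psi\equiv1$ if $\kappa=0$. The function $b=(1+p)^\theta$ is bounded in $L^\infty L^{\alpha-1}$. By \eqref{G2}, it satisfies
\[
\partial_tb+\Div(b\vv)=B\Div\vv,\qquad|B|\le Cb .
\]
Put $A=\|\psi^2b\|_{L^\alpha(Q)}$. We test \eqref{d3} with $\vp=\psi\nabla\Delta^{-1}(\psi^3b)$, which is allowed because $b$, $\vv$ and $\Div\vv$ are bounded for fixed $n$. With $\cA p=p-\cH p$, we get
\begin{align*}
A^\alpha\le\int_Q\psi^4(1+p)b&=\int_Q(1+p)\Big(\psi\intT\psi^3b-\nabla\psi\cdot\nabla\Delta^{-1}(\psi^3b)\Big)+\Big[\intT\vm\cdot\vp\Big]_{t=0}^{t=T}\\
&\quad+\int_Q(\bS+\cH p\,\bI-\vm\otimes\vv):\nabla\vp-\int_Q\vm\cdot\partial_t\vp .
\end{align*}
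The first term is at most $C(1+A)$. Indeed, $\nabla\psi\neq0$ only if $\alpha>d$, and then $\nabla\Delta^{-1}$ maps $L^\alpha$ into $L^\infty$. The second term is bounded, since \eqref{G3} implies $\frac1\gamma+\frac2{\alpha-1}<1+\frac2d$, so that $W^{1,\alpha-1}\subset L^{2\gamma/(\gamma-1)}$. The third term is at most $CA$, by \eqref{d1} and \eqref{d2}.

For the last term we use
\[
\partial_t(\psi^3b)=-\Div(\psi^3b\vv)+\psi^3B\Div\vv+3\psi^2b(\partial_t\psi+\vv\cdot\nabla\psi).
\]
Since $\frac1{q'}=\frac1\alpha+\frac1s$, the operator $\nabla\Delta^{-1}$ maps $L^{\alpha/2}$ into $L^{q'}$. Together with the Calder\'on--Zygmund estimate, this gives
\[
\|\partial_t\vp\|_{q'}\le C\|\psi^2b\|_\alpha(1+\|\vv\|_{W^{1,\alpha}}).
\]
By \eqref{d1} and $2+\vartheta<\alpha$, the last term is also at most $CA$. Hence $A\le C$, and $b^\alpha=(1+p)^{\alpha'}$ gives the claim.
\end{proof}

\subsection{Local energy balance}

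In $U$, the limits $\Ov p$ and $\Ov P$ are now functions in $L^{\alpha'}_{\rm loc}$. By convexity, $e=\Ov P-P\ge0$. Let $\bT_n=\bS_n-\cA p_n\bI$ and $\bT=\bS-\Ov p\,\bI$. Define measures $\mathbf R$ and $\mathfrak d$ in $U\cap Q$, and a bounded function $\mu$, by the weak-$*$ limits
\[
\bT_n\widetilde\vu_n\rightharpoonup\mathbf R,\qquad\bS_n:\bD\widetilde\vu_n\rightharpoonup\mathfrak d,\qquad|\chi_n-\chi|\rightharpoonup\mu .
\]
Note that $\mu=0$ if $\kappa>0$.

Lemma \ref{LK} and renormalization give, locally in $U\cap Q$ and for large $n$,
\begin{multline*}
\partial_t(K_n+P_n)+\Div\big((K_n+P_n)\vv_n-\bT_n\vu_n\big)+\bS_n:\bD\vu_n\\
=(\cA p_n\Div\vu_n-p_n\cA\Div\vu_n)+(p_n\cA\omega_n-\omega_n\cA p_n)-\omega_n\cH p_n .
\end{multline*}
The last term is non--positive. Tested with a smooth function, the two brackets are $O(\ell_n)$, by the symmetry of $\cA$, \eqref{d2} and Lemma \ref{LP}.

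The equation $\partial_tP_n+\Div(P_n\vv_n)=-p_n\Div\vv_n$ makes $P_n$ locally compact in $L^{\alpha'}W^{-1,\alpha'}$, so $P_n\vv_n\to\Ov P\vu$ in distributions. Using \eqref{d4}, we can let $n\to\infty$. From the result we subtract the two identities
\[
\partial_tK+\Div(K\vu-\bT\vu)+\bT:\bD\vu=0,\qquad\partial_tP+\Div(P\vu)+p\Div\vu=0,
\]
which hold in $U\cap Q$ by Lemma \ref{LK} and Section \ref{DL}. We arrive at
\begin{equation}\label{d6}
\partial_te+\Div(e\vu)+(\Ov p-p)\Div\vu+\mathfrak d\le\Div\mathbf R\quad\mbox{in }U\cap Q .
\end{equation}

\begin{Lemma}\label{LD}
We have $\mathfrak d\ge-C\mu(1+|\bD\vu|^\alpha)$, and $\mathfrak d\ge0$ if $F_1=F_2$. For each $L\ge1$,
\begin{equation}\label{d7}
|\Ov p-p|+\mu\le C_L\,e\quad\mbox{a.e.\ in }U\cap\{1/L\le\vr\le L\}.
\end{equation}
Finally, ${\rm ess}\lim_{t\to0}\int_{\{x:(t,x)\in U\}}e(t,x)\,{\rm d}x=0$.
\end{Lemma}

\begin{proof}
Choose a measurable $\bS^0\in\partial F(\chi,\bD\vu)$. Then $\mathfrak d$ is also the limit of $(\bS_n-\bS^0):\bD\widetilde\vu_n$. This expression is non--negative where $\chi_n=\chi$, and everywhere if $F_1=F_2$. At all points, it is at least
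\[
F(\chi_n,\bD\vu_n)-F(\chi_n,\bD\vu)-|\bS^0||\bD\widetilde\vu_n|\ge-C(1+|\bD\vu|^\alpha),
\]
by \eqref{G1} and Young's inequality. This proves the first statement.

By symmetry, it suffices to prove \eqref{d7} on the set where $\chi=1$. There $\vr_n^2\to0$ in $L^1$. By Lemma \ref{LP}, the second phase then does not contribute to $\Ov p$ or $\Ov P$. For $r\in[1/L,L]$ and $z\ge0$, hypothesis \eqref{G2} gives
\[
|p_1(z)-p_1(r)-p_1'(r)(z-r)|+1_{\{z=0\}}\le C_L\big(P_1(z)-P_1(r)-P_1'(r)(z-r)\big).
\]
Take $z=\vr_n^1$ and $r=\vr$, recall that $1-\chi_n=1_{\{\vr_n^1=0\}}$ if $\kappa=0$, and pass to the weak limit.

Lastly, \eqref{b5} implies $\cE(t)+(\Ov P-P)(t)(\Td)\le\cE_0$ for a.a.\ $t$, where $\Ov P-P$ is a non--negative measure. By weak continuity, $\liminf_{t\to0}\cE(t)\ge\cE_0$.
\end{proof}

The next lemma shows that the flux defect $\mathbf R$ does not act on the fluid. For $L\ge1$, choose a smooth $\zeta:[0,\infty)\to[0,1]$ with $\zeta=0$ on $[0,\frac1{2L}]$ and $\zeta=1$ on $[\frac1L,\infty)$. The function $\sigma_r=[\zeta(\vr)]_{2r}$ is continuous in $\Ov Q$. Put $\nu=\frac1\alpha-\frac1s>0$.

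\begin{Lemma}\label{LR}
Let $O\subset Q$ be open with $\Ov O\subset U$. For all small $r$ and $\ep$,
\[
\big|\Div[\mathbf R]_r\big|\big(O\cap\{\sigma_r>1-\ep\}\big)\le C\ep^\nu,
\]
where $C$ is independent of $r$ and $\ep$.
\end{Lemma}

\begin{proof}
Suppose $\sigma_r(t,x)>1-\ep$. Let $B=B_r(x)$ and $B'=B\cap\{\vr(t,\cdot)\ge\frac1{2L}\}$. Then $|B\setminus B'|\le C\ep|B|$. The inequalities of H\"older and Sobolev give
\[
\|\widetilde\vu_n\|_{L^\alpha(B\setminus B')}\le C\ep^\nu\big(r\|\nabla\widetilde\vu_n\|_{L^\alpha(B)}+\|\widetilde\vu_n\|_{L^\alpha(B)}\big).
\]
For small $\ep$ the last term can be absorbed. We obtain
\[
\big|\Div[\bT_n\widetilde\vu_n]_r(t,x)\big|\le\frac C{r^d}\|\bT_n\|_{L^{\alpha'}(B)}\Big(\ep^\nu\|\nabla\widetilde\vu_n\|_{L^\alpha(B)}+\frac1r\|\widetilde\vu_n\|_{L^\alpha(B')}\Big).
\]
Integrate over the open set $O\cap\{\sigma_r>1-\ep\}$. By H\"older's inequality, Fubini's theorem and Lemma \ref{LP}, the integral is at most
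\[
C\ep^\nu+\frac Cr\big\|1_{\{\vr\ge1/(2L)\}}\widetilde\vu_n\big\|_{L^\alpha(Q)} .
\]
Now let $n\to\infty$, using \eqref{d4} and the lower semicontinuity of the total variation on open sets.
\end{proof}

\subsection{Strong convergence of the density}

Fix $k$ and $j$. Let $L=\exp(2k)$ and $\xi(z)=z\beta_k(z)\beta_k(1/z)$. Then $\xi$ is supported in $[1/L,L]$, and $|\xi(z)-z\xi'(z)|\le Cz/k$. Let $\Phi:[0,1]\to[0,1]$ be smooth, with $\Phi=0$ on $[0,1-\ep]$ and $\Phi(1)=1$.

By \eqref{b6}, \eqref{d6} and Lemma \ref{LD}, we have near ${\rm supp}\,\psi_k$
\begin{gather*}
D_t[\vr]_r=-\vr\Div\vu+o(1),\qquad D_t\sigma_r=-\vr\zeta'(\vr)\Div\vu+o(1),\\
D_t[e]_r\le f+\Div[\mathbf R]_r+o(1),\qquad f=-(e+\Ov p-p)\Div\vu+C\mu(1+|\bD\vu|^\alpha),
\end{gather*}
where $o(1)\to0$ in $L^1$ as $r\to0$. On $\{1/L\le\vr\le L\}$ we have $\zeta(\vr)=1$ and $\zeta'(\vr)=0$, and \eqref{d7} gives $f\le C_k\,e\,(1+|\bD\vu|^\alpha)$ there.

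We compute $\frac{{\rm d}}{{\rm d}t}\intT\Psi=\intT(D_t\Psi+\Psi\Div\vu)$, in the sense of distributions on $(0,T)$, for
\[
\Psi=\psi_k\,\Phi(\sigma_r)\,\xi([\vr]_r)\,\beta_j([e]_r).
\]
To justify the chain rule, we mollify $[e]_r$ in time as well, use $\beta_j'\ge0$, and remove this mollification at fixed $r$. The coefficient of $\Div[\mathbf R]_r$ is bounded by the continuous function $C_{j,k}\psi_k\Phi(\sigma_r)$. So this term contributes at most $C_{j,k}\ep^\nu$, by Lemma \ref{LR}.

All other terms converge as $r\to0$, being products of bounded factors that converge in measure with factors that converge in $L^1$. The term containing $\Phi'$ vanishes in the limit, because $\xi\zeta'=0$. Next let $\ep\to0$. Using $e\beta_j'(e)\le C/j$ and the last statement of Lemma \ref{LD}, we obtain for a.a.\ $\tau$
\[
\intT\psi_k\,\xi(\vr)\beta_j(e)(\tau)\le\int_Q\vr|D_t\psi_k|+\frac Ck\int_Q\vr|\Div\vu|+\frac{C_k}j\int_Q(1+|\bD\vu|^\alpha).
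\]
Let $j\to\infty$, and then $k\to\infty$. By \eqref{d5}, we conclude that $e=0$ a.e.\ in $U\cap\{\vr>0\}$. Since $P_i$ are strictly convex, $\vr_n^i\to\vr^i$ in measure on this set.

On $\{\vr=0\}$ we have $\vr_n\to0$ in $L^1$. Hence $\vr^i_n\to\vr^i$ in $L^1(Q)$. By Lemma \ref{LP} and \eqref{d7},
\begin{equation}\label{d8}
e=0\ \mbox{ and }\ \Ov p=p\ \mbox{ a.e.\ in }U,\qquad\mu=0\ \mbox{ a.e.\ in }\{\vr>0\}.
\end{equation}

\subsection{The viscous stress}

We have $\bS_n:\bD\vu_n=\chi_nW_1(\bD\vu_n,\bS_n)+(1-\chi_n)W_2(\bD\vu_n,\bS_n)$. The functions $\chi_n$ converge strongly on $\{\vr>0\}$, and in the whole of $Q$ if $\kappa>0$. On the remaining set we use $W_i\ge W_0$. Lower semicontinuity of convex integrals, as in \eqref{c2}, gives
\begin{equation}\label{d9}
\liminf_{n\to\infty}\int_E\bS_n:\bD\vu_n\ge\int_EW\quad\mbox{for every measurable }E\subset Q .
\end{equation}
In particular, $\bS:\bD\vu+\mathfrak d\ge W$ as measures in $U\cap Q$.

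By \eqref{d8}, the inequality \eqref{d6} reduces to $\mathfrak d\le\Div\mathbf R$. By Lemma \ref{LD}, the singular part of $\mathfrak d$ is non--negative, and its absolutely continuous part $\mathfrak d^a$ is non--negative in $\{\vr>0\}$.

Mollify the inequality and integrate it against $\psi\Phi(\sigma_r)$, with $0\le\psi\in C_c(U\cap Q)$ and $L$ arbitrary. Letting $r\to0$, Lemma \ref{LR} gives $\int_Q\psi\,\Phi(\zeta(\vr))\,\mathfrak d^a\le C\ep^\nu$, and therefore
\[
\int_{\{\vr\ge1/L\}}\psi\,\mathfrak d^a\le C\ep^\nu .
\]
Hence $\mathfrak d^a=0$, and so $\bS:\bD\vu\ge W$, a.e.\ in $\{\vr>0\}$. This is (ii).

If $\kappa=0$ and $F_1=F_2$, then $\mathfrak d\ge0$ and $U=\Ov Q$. Testing $\mathfrak d\le\Div\mathbf R$ with functions of time alone gives $\mathfrak d=0$. As $W_0=W_1$ in this case, (ii) holds a.e.\ in $Q$.

Finally, let $\pi$ be the restriction of $\Ov p$ to $\Sigma$. Since $\vr=0$ a.e.\ in $\Sigma$, \eqref{d8} gives $\Ov p=p+\pi$. This proves (i), (iv) and (v).

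By \eqref{G2}, there is $c_0>0$ such that $c_0p_i(z)\le P_i(z)+\ep+C_\ep z$ for all $z\ge0$ and $\ep>0$. Passing to the limit and restricting to $\Sigma$, we find $\Ov P\ge P+c_0\pi$. We integrate \eqref{b5} against non--negative weights in $\tau$, let $n\to\infty$, and use \eqref{d9}. This gives (iii) and completes the proof of Theorem \ref{T2}.

\end{document}
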